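# Gaussian free field limits without symmetry: solid-on-solid, anisotropic and disordered height functions at all temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the scaling limit, at every temperature, of a class of two-dimensional integer-valued height functions with finite-range interactions. The class contains the Discrete Gaussian model, the solid-on-solid model and all $|\nabla h|^p$ models with $1\le p\le2$. No lattice symmetry is assumed, and the couplings may be random, stationary and ergodic. The limit is either zero or a Gaussian free field whose effective temperature matrix $\Sigma$ satisfies $\sqrt{\det\Sigma}\ge2/\pi$. In particular, the solid-on-solid model converges to the Gaussian free field throughout its delocalised phase, including the transition point.

## 1. Introduction

### 1.1 Previous results

Bauerschmidt, Park and Rodriguez [1] proved that the Discrete Gaussian model with a square-symmetric finite-range interaction converges to a multiple of the Gaussian free field (GFF). Their theorem holds at sufficiently high temperature, on tori of side $L^N$.

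The strongest subsequent result is the preprint [2]. For the same models it proves Gaussian limits at every temperature, with free, Dirichlet and periodic boundary conditions. It shows that the normalised effective temperature is $0$ in the localised phase, at least $8\pi$ in the rough phase, and exactly $8\pi$ at the threshold. The companion preprint [3] treats the nearest-neighbour Bessel weights dual to the XY model. Both use representations by lattice Gaussians, and reflections in the axes and diagonals.

For the solid-on-solid (SOS) and $|\nabla h|^p$ models at zero slope, logarithmic delocalisation is known at high temperature [4, 6]. Lammers [5] proved it throughout the delocalised phase, where he conjectures GFF convergence. Delocalisation with disorder is studied in [7], and GFF limits for tilted low-temperature interfaces in [8]. To my knowledge, no zero-slope scaling limit was known at any rough temperature for SOS, for $1<p<2$, or with random couplings.

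### 1.2 Results

Fix a finite set $J=-J\subset\mathbb Z^2\setminus\{0\}$ containing $e_1,e_2$. The *edges* are the pairs $\{x,x+j\}$ with $j\in J$. An even function $V:\mathbb Z\to[0,\infty)$ with $V(0)=0$ is *admissible* if:

- **(A1)** $V''(n)=V(n+1)-2V(n)+V(n-1)$ is nonnegative and nonincreasing for $n\ge0$.
- **(A2)** The kernel $k_V(s,d)=1_{\{s\equiv d \bmod 2\}}\,e^{-V((s+d)/2)-V((s-d)/2)}$ is positive semidefinite on $\mathbb Z$.

The potential $c|n|^p$ is admissible for $1\le p\le2$. Condition (A1) is immediate for $p=1$. For $p>1$, $V''$ is a multiple of the convolution of $(1-|t|)_+$ and $|t|^{p-2}$, which are even and unimodal. Condition (A2) is immediate for $p=2$. For $p<2$, write $|t|^p=c_p\int_0^\infty(1-\cos t\theta)\theta^{-1-p}d\theta$. Then use
$$\cos\tfrac{(s+d)\theta}2+\cos\tfrac{(s-d)\theta}2=2\cos\tfrac{s\theta}2\cos\tfrac{d\theta}2\tag{1}$$
and the Schur product theorem.

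Let $(V_e)$ be a family of admissible potentials with $V_e(1)\ge c_0>0$. Its law $\mathbf P$ is assumed stationary and ergodic under translations. Periodic families are included, through a random shift. Heights $h_x\in\mathbb Z$ have weight $\prod_e e^{-V_e(\nabla_eh)}$, and $E$ denotes expectation at fixed environment.

Cut each square of $N^{-1}\mathbb Z^2$ along its north-east diagonal. Let $\hat h$ be the continuous piecewise affine function with $\hat h(x/N)=h_x$. Put $U=[0,1]^2$ and $\Lambda_N=\{0,\dots,N\}^2$. We consider three settings.

- **Free.** Here $h\in\mathbb Z^{\Lambda_N}/\mathbb Z$, only edges inside $\Lambda_N$ are used, and $\mathcal H=H^1(U)/\mathbb R$.
- **Dirichlet.** Here $D$ is any bounded open set, $h=0$ off $D_N=\{x:\operatorname{dist}_\infty(x/N,D^c)>1/N\}$, and $\mathcal H=H^1_0(D)$.
- **Torus**, for nonrandom translation-invariant potentials. Here $h\in\mathbb Z^{(\mathbb Z/N\mathbb Z)^2}/\mathbb Z$ and $\mathcal H=H^1(\mathbb T^2)/\mathbb R$.

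**Theorem 1.** *There is a deterministic symmetric matrix $\Sigma\ge0$ with the following properties.*

*(a) Either $\Sigma=0$ or $\sqrt{\det\Sigma}\ge2/\pi$.*

*(b) In each setting, for every continuous linear functional $\ell$ on $\mathcal H$,*
$$\log E\,e^{\ell(\hat h)}\longrightarrow\tfrac12G(\ell)\qquad\text{in $\mathbf P$-probability as }N\to\infty.$$
*Here $G=0$ if $\Sigma=0$. Otherwise*
$$G(\ell)=\sup_{v\in\mathcal H}\{2\ell(v)-a(v,v)\},\qquad a(u,v)=\int\nabla u\cdot\Sigma^{-1}\nabla v .$$

For $\ell=(f,\cdot)$, the limit is the GFF covariance $G(\ell)=(f,(-\nabla\cdot\Sigma^{-1}\nabla)^{-1}f)$.

**Corollary 2.**

*(i) Let $\Sigma\neq0$ and let $f\in C_c^\infty(\mathbb R^2)$ have mean zero. Impose zero boundary conditions outside any finite sets containing $[-k_NN,k_NN]^2\cap\mathbb Z^2$, where $k_N\to\infty$. Then (b) holds for $(f,\hat h)$, with the full-plane covariance.*

*(ii) For nonrandom translation-invariant potentials, let $v_N=\operatorname{Var}h_0$ with zero boundary conditions outside $(-N,N)^2$. If $\Sigma=0$ then $v_N=o(\log N)$, and if $\Sigma\ne0$ then $v_N\to\infty$. For the nearest-neighbour model with a single admissible potential, $\Sigma\ne0$ if and only if $v_N\to\infty$.*

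*(iii) Let $V_e(n)=c_e|n|^p/\beta$, with $1\le p\le2$ and $c_e$ bounded away from $0$ and $\infty$. Then $\{\beta:\Sigma\ne0\}=[\beta_c,\infty)$ for some $\beta_c\in(0,\infty]$. If $p=2$, or if the model is nearest-neighbour, then $\beta_c<\infty$.*

The model of [1] is the case $\sigma=2\pi h$ and $V(n)=2\pi^2n^2/(\beta|J|)$. In its notation, $\beta_{\rm eff}/v_J^2=4\pi^2\sqrt{\det\Sigma}$, so $2/\pi$ corresponds to $8\pi$.

**What is new.** Theorem 1 extends the Gaussian limit of [1, 2] and the gap of [2] in three directions at once: non-quadratic potentials including SOS, interactions with no symmetry, and quenched disorder. Corollary 2 proves the convergence part of Lammers' conjecture for all potentials satisfying (A2).

I do not extend the equality at the threshold proved in [2, 3], and I do not treat Bessel weights. Nor do I prove that $\Sigma=0$ implies bounded variance, beyond the last case of Corollary 2(ii).

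**Method and credit.** Section 2 uses Ginibre's duplicate variables [9] to obtain inequalities of Fröhlich–Park [10] and Regev–Stephens-Davidowitz [11]; see also [12]. Sections 3–4 run parallel to the cutting, saturation and charge arguments of [2, 3]. Those papers pass from affine to general test functions by reflections. We use instead an estimate on sign clusters (Proposition 10) and the inequality $|e^{is}-e^{it}|\le|s-t|$. The association property of the clusters is due to Lammers and Ott [13, 5]. As in [2], Dirichlet conditions are reached by exploring an annulus.

**Conventions.** Constants $c,C>0$ never depend on $N$ or on the environment. Distances are in the sup norm, and $a(v)=a(v,v)$. To prove a convergence in probability, we may pass to a subsequence on which earlier convergences hold almost surely, and then fix the environment. By (2) below, countably many test functions suffice for this.

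## 2. Correlation inequalities

For a finite set $\mathsf E$ of oriented edges and a subgroup $\Gamma\subset\mathbb Z^{\mathsf E}$, let
$$P_\Gamma(\eta)\propto1_\Gamma(\eta)\prod_e e^{-V_e(\eta_e)}.$$
In each setting, the law of $\eta=\nabla h$ has this form. For a linear function $X$, put $M(X)=Ee^X$ and $\varphi(X)=E\cos X$.

Let $\eta,\eta'$ be independent samples from a symmetric law on $\mathbb R^n$ with finite variance. Put $s=\eta+\eta'$ and $d=\eta-\eta'$. Call the law *Ginibre* if the symmetric form $\langle u,w\rangle=E[u(s)w(d)]$ is positive semidefinite on square-integrable functions.

Under $P_\Gamma$, the law of $(s,d)$ is proportional to $1_{\{s\in\Gamma,\ s-d\in2\Gamma\}}\prod_e k_{V_e}(s_e,d_e)$. This is a product of positive semidefinite kernels, so $P_\Gamma$ is Ginibre. By (1), it remains so after reweighting by $\exp\sum_j\cos Y_j$ with $Y_j$ linear. Adjoining an independent centred Gaussian vector also preserves the property, since its sum and difference variables are i.i.d.

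**Lemma 3.** *For a Ginibre law and linear $X,Y$:*

1. *$M(X)^2M(Y)^2\le M(X+Y)M(X-Y)$.*
2. *$M(X)\ge e^{\operatorname{Var}X/2}$ and $\varphi(X)\ge e^{-\operatorname{Var}X/2}$.*
3. *Reweighting by a nonnegative function that is a mixture of cosines of linear functions decreases $M(X)$ and $\operatorname{Var}X$, and increases $\varphi(X)$. For laws on $\mathbb Z^{\mathsf E}$, so does conditioning on a subgroup.*

*Proof.* The addition formula gives $\langle\cosh\frac{X+Y}2,\cosh\frac{X-Y}2\rangle=M(X)M(Y)$. Item 1 follows by Cauchy–Schwarz. The same computation with $\cos$ gives $\varphi\ge0$ and item 1 for $\varphi$.

Taking $X=Y$ and iterating gives $M(X)\ge M(2^{-k}X)^{4^k}$, and likewise for $\varphi$. Letting $k\to\infty$ gives item 2.

Write each covariance as half the expected product of the differences between the two samples. This gives
$$\operatorname{Cov}(\cosh X,\cos Y)=-2\langle u_1,u_1\rangle,\quad\operatorname{Cov}(X^2,\cos Y)=-\langle u_2,u_2\rangle,\quad\operatorname{Cov}(\cos X,\cos Y)=2\langle u_3,u_3\rangle,$$
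where $(u_1,u_2,u_3)=(\sinh\frac X2,\,X,\,\sin\frac X2)\sin\frac Y2$. Finally, the indicator of a subgroup is the average of $\cos Y$ over its annihilator. ∎

Convexity gives $V_e(n)\ge c_0|n|$. Comparing $P_\Gamma$ with the product measure $P_{\mathbb Z^{\mathsf E}}$, we get
$$\log M\Big(\sum F_e\eta_e\Big)\le C\sum F_e^2\qquad\text{if }\max|F_e|\le c.\tag{2}$$

Say that a linear functional $\ell$ of the heights has *cost* at most $A$ if $\ell(u)^2\le A\sum(\nabla_eu)^2$ for all real $u$ obeying the boundary condition. The sum is over nearest-neighbour edges. In that case $\ell=\sum F_e\eta_e$ with $\sum F_e^2\le A$, so
$$E\cosh(c\,\ell/\sqrt A)\le C,\qquad E\,\ell^{2k}\le C_kA^k.\tag{3}$$

## 3. The matrix $\Sigma$

For a vector field $F\in L^2$, put $\eta_N(F)=\int F\cdot\nabla\hat h=\sum F_e\eta_e$. For a nearest-neighbour edge $e$ in direction $i$, the coefficient $F_e$ is $N$ times the integral of $F_i$ over the triangles adjacent to $e$. Hence $\sum F_e^2\le\|F\|_2^2$ and $\max|F_e|\to0$. Every $\ell\in\mathcal H^*$ has the form $\ell(v)=\int F\cdot\nabla v$.

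Let $\Sigma_L$ be the covariance matrix of $L^{-1}\big(\sum_{e}\eta_e\big)_{i=1,2}$ under the free law on $\Lambda_L$. The $i$-th sum is over nearest-neighbour edges in direction $i$. By (3), $\Sigma_L$ is uniformly bounded.

**Lemma 4.** *$\Sigma_L$ converges in $L^1(\mathbf P)$ to a deterministic matrix $\Sigma$, and $\Sigma\le\mathbf E\Sigma_L+(C/L)\,\mathrm{Id}$. In each setting, for $F\in L^2$, almost surely*
$$\limsup_N\log M(\eta_N(F))\le\tfrac12\int F\cdot\Sigma F.\tag{4}$$
*Given a finite union $Z$ of segments, (4) also holds for any subgroups whose elements are gradients on every lattice square avoiding $NZ$.*

*Proof.* Work in a square containing the domain, or in a fundamental domain of the torus. First let $F$ be continuous. Partition $\mathbb Z^2$ into translates of $\Lambda_L$. Drop all constraints except that $\eta$ is a gradient on each tile that lies in the square and avoids $NZ$. This increases $M$, and makes these tiles and the remaining edges independent.

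By Taylor expansion, the tile at $x$ contributes to $\log M$ the amount
$$\frac{L^2}{2N^2}F(x/N)\cdot\Sigma_L^xF(x/N)+o(N^{-2}),$$
uniformly in $x$, where $\Sigma_L^x$ is the translate of $\Sigma_L$. The remaining edges contribute at most $C\|F\|_\infty^2/L+o(1)$. Average over the $(L+1)^2$ positions of the tiling and apply the ergodic theorem:
$$\limsup_N\log M(\eta_N(F))\le\tfrac12\int F\cdot(\mathbf E\Sigma_L)F+C\|F\|_\infty^2/L .$$

Take $F$ equal to a constant vector $\xi$ in the free setting. Lemma 3(2) gives $\limsup_N\xi\cdot\Sigma_N\xi\le\xi\cdot(\mathbf E\Sigma_L)\xi+C|\xi|^2/L$ almost surely. Taking expectations shows that $\mathbf E\Sigma_L$ has a limit $\Sigma$, satisfying the stated bound. Then $\limsup_N\xi\cdot\Sigma_N\xi\le\xi\cdot\Sigma\xi$ almost surely, while the means converge. This implies convergence in $L^1$.

Letting $L\to\infty$ proves (4) for continuous $F$. Approximation, Hölder's inequality and (2) extend it to $L^2$. ∎

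Since $M\ge1$, this proves Theorem 1 when $\Sigma=0$. **From now until Section 8, assume $\Sigma\ne0$.**

**Lemma 5.** *In the free setting, let $\xi\cdot\Sigma\xi=1$, $u(x)=x\cdot\Sigma\xi$ and $X=\eta_N(\xi)$. Let $\ell_1,\dots,\ell_k\in\mathcal H^*$. In every subsequential limit in law, $X$ is standard Gaussian and independent of $(\ell_i(\hat h)-\ell_i(u)X)_{i\le k}$. In particular,*
$$\limsup_N\varphi(\ell_1(\hat h))\le e^{-\ell_1(u)^2/2}.$$

*Proof.* By (2), Laplace transforms converge along the subsequence. Let $\psi$ be the limit of $\log M$. Lemmas 3(2) and 4 give $\psi(tX)=t^2/2$.

Any linear combination $Y$ of the variables $\ell_i(\hat h)-\ell_i(u)X$ equals $\eta_N(F)$ with $\int F\cdot\Sigma\xi=0$. By (4), the function $r(t)=\psi(tX+Y)-t^2/2$ is bounded above. Lemma 3(1), applied to $tX+Y$ and $sX$, gives $r(t+s)+r(t-s)\ge2r(t)$. A convex function on $\mathbb R$ that is bounded above is constant. Thus $\psi(tX+Y)=t^2/2+\psi(Y)$. ∎

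## 4. Charges and the gap

Let $\ell\in H^1(U)^*$ satisfy $\ell(1)\in2\pi\mathbb Z$. Modulo $2\pi$, $\ell(\hat h)$ equals $\ell(\hat h)-\ell(1)h_0$, which is a linear function of $\eta$. So $\varphi_L(\ell)=E\cos\ell(\hat h)$ is well defined under the free law on $\Lambda_L$, and Lemma 3 applies to it.

In this section $N=2nL$, with $n$ fixed and $L\to\infty$. For $j\in\{0,\dots,n-1\}^2$, put
$$U_j=\frac{2j+U}{2n},\qquad\Lambda^j=2Lj+\Lambda_L,\qquad\ell^j(v)=\ell\Big(v\Big(\frac{2j+\cdot}{2n}\Big)\Big).$$
The squares $\Lambda^j$ are disjoint. Write $\varphi_L^j$ for the translate of $\varphi_L$ to $\Lambda^j$.

**Lemma 6.** *If $\ell(1)\in2\pi\mathbb Z\setminus\{0\}$, then $\varphi_L(\ell)\to0$ in probability.*

*Proof.* Suppose that $\mathbf P(\varphi_L(\ell)\ge\delta)\ge\delta$ along a sequence of $L$. With probability at least $\delta/2$, at least $\delta n^2/2$ indices $j$ satisfy $\varphi_L^j(\ell)\ge\delta$.

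Order these indices by the value of $u(j/n)$, with $u$ as in Lemma 5. Put $q_j=1$ on the upper half and $q_j=-1$ on an equally large lower half. Put $q_j=0$ elsewhere. A strip $\{|u-t|\le\alpha\}$ contains at most $C(\alpha n^2+n)$ of the points $j/n$. So for large $n$ we have $\sum q_ju(j/n)\ge c_\delta n^2$.

The functional $Y=\sum q_j\ell^j$ therefore satisfies $Y(1)=0$ and $|Y(u)|\ge c_\delta n^2$. Decoupling the squares $\Lambda^j$ by Lemma 3(3) gives $\varphi_N(Y)\ge\delta^{n^2}$. Lemma 5, applied to the finitely many possible $Y$, gives $\varphi_N(Y)\le e^{-c_\delta^2n^4/2}+o(1)$ in probability. For large $n$ this is a contradiction. ∎

**Proposition 7.** $\sqrt{\det\Sigma}\ge2/\pi$.

*Proof.* Suppose that $\sqrt{\det\Sigma}<\tau<2/\pi$. Let $\theta(v)$ be $2\pi$ times the mean of $v$ on the right side of $U$. Put $z_L=\varphi_L(\theta)$ and $z^j=\varphi_L^j(\theta)$. Let $I=\{j:U_j\subset[\frac14,\frac34]^2\}$, so that $|I|\ge cn^2$.

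*Step 1: flows.* We claim that for large $n$ and $j\in I$ there is $F^j\in L^2$ such that
$$\theta(v)-\theta^j(v)=\int F^j\cdot\nabla v,\qquad\int F^j\cdot\Sigma F^j\le2\pi\tau\log n,$$
and such that $\eta_N(F^j)$ involves no edge inside $\Lambda^j$ when $L$ is large.

First use a constant horizontal field on the adjacent square to move the right side of $U_j$ one side length to the right. This has bounded energy. Call the resulting side functional $\tilde\theta^j$.

Choose $\Sigma'>\Sigma$ with $\sqrt{\det\Sigma'}<\tau$. Let $\mathcal D(v)$ be the integral of $\nabla v\cdot\Sigma'^{-1}\nabla v$ over $U$ minus the concentric double of $U_j$. In coordinates making $\Sigma'$ isotropic, consider the means of $v$ on circles of radii $C/n$ and $c$ around $U_j$. By Cauchy–Schwarz along rays, their squared difference is at most
$$\frac{\sqrt{\det\Sigma'}}{2\pi}(\log n)\,\mathcal D(v).$$
The scale-invariant trace and Poincaré inequalities compare these means with $\tilde\theta^j(v)/2\pi$ and $\theta(v)/2\pi$, up to $C\mathcal D(v)^{1/2}$. Hence
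$$|\theta(v)-\tilde\theta^j(v)|\le\Big(\big(2\pi\sqrt{\det\Sigma'}\log n\big)^{1/2}+C\Big)\mathcal D(v)^{1/2}.$$
The Riesz representation theorem supplies the rest of $F^j$.

*Step 2: partial gluing.* Let $P_0$ be the product of the free laws on the $\Lambda^j$, $j\in I$, and the law on restrictions of gradients to all other edges of $\Lambda_N$. Fix $x_j\in\Lambda^j$, and regard $\theta^j(\hat h)-2\pi h_{x_j}$ as a linear function of $\eta$ on $\Lambda^j$. Define
$$Y_j=\eta_N(F^j)+\big(\theta^j(\hat h)-2\pi h_{x_j}\big).$$
The two terms are independent under $P_0$, so
$$\varphi_0(Y_j)\ge z^j\exp\big(-\tfrac12\operatorname{Var}_0\eta_N(F^j)\big).$$
This variance is always at most $C_n$. By Lemma 4, it is at most $2\pi\tau\log n+1$ with probability tending to one.

On the subgroup of true gradients, every $Y_j$ equals $\theta(\hat h)$ modulo $2\pi$. Fix $o\in I$. The weight $\Theta=\exp\sum_{j\in I\setminus\{o\}}\cos(Y_j-Y_o)$ is constant on that subgroup. Lemma 3(3) therefore gives
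$$z_N\ge\frac{E_0[\Theta\cos Y_o]}{E_0\Theta}.$$

Expand $e^{\cos t}\propto\sum_{q\in\mathbb Z}b_qe^{iqt}$, where $b_0=1$, $0<b_q\le1$ and $\sum b_q<\infty$. All terms in the numerator are nonnegative. Keeping $q=0$ and the unit vectors bounds it below by $b_1\sum_{j\in I}\varphi_0(Y_j)$.

In the denominator, a term with $q_j\ne0$ contains a factor from $\Lambda^j$. Up to a boundary flow of vanishing norm, this factor is $\varphi_L^j(\ell)$ for a fixed $\ell$ with $\ell(1)=2\pi q_j$. By Lemma 6, the denominator tends to $1$ in probability.

*Step 3: iteration.* With probability tending to one, we obtain
$$z_N\ge cn^{-\pi\tau}\sum_{j\in I}z^j\ge c'n^{2-\pi\tau}\Big(\prod_{j\in I}z^j\Big)^{1/|I|}.$$
Also $z_N\ge\varphi_0(Y_j)\ge e^{-C_n}z^j$ always. Choose $n$ with $c'n^{2-\pi\tau}\ge e$. Then $\mathbf E\log z_{2nL}\ge\mathbf E\log z_L+\frac12$ for all large $L$. These expectations are finite by Lemma 3(2), and they are nonpositive. Iterating gives a contradiction. ∎

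This proves Theorem 1(a), so $\Sigma$ is invertible. For $v\in\mathcal H$, put $X_v=a(v,\hat h)$. Lemmas 3 and 4 give
$$\limsup\operatorname{Var}X_v\le2\limsup\log M(X_v)\le a(v).$$
Call $v$ *saturated* if $\operatorname{Var}X_v\to a(v)$. In that case $\log M(X_v)\to a(v)/2$. By the parallelogram law and (3), the saturated functions form a closed linear subspace. Every $\ell\in\mathcal H^*$ equals $a(v,\cdot)$ for some $v$, and then $G(\ell)=a(v)$. **It remains to prove that every $v$ is saturated.**

## 5. Sign clusters

Let $\mu$ be the infinite measure on $\mathbb Z^{\Lambda_N}$ with the free weights, normalised by $\mu(h_0=0)=1$. It is the free gradient law times counting measure on $h_0$. For nonempty $K\subset\Lambda_N$, let $P^K$ be the probability law with these weights and $h=0$ on $K$.

Given $h$, open each edge $e=xy$ with $h_xh_y>0$ independently, with probability
$$1-e^{V_e(|h_x|-|h_y|)-V_e(|h_x|+|h_y|)}.$$
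All other edges are closed. Let $\omega$ be the set of open edges, and put $\zeta=(|h|,\omega)$.

A closed edge has weight $e^{-V_e(|h_x|+|h_y|)}$, whatever the signs. So, given $\zeta$, the clusters $\mathcal C$ of $\omega$ carry independent uniform signs $\sigma_{\mathcal C}$. Sites of height zero count as singleton clusters. If $\nu_{\mathcal C}\ge0$ is the interpolation of $|h|1_{\mathcal C}$, then
$$\hat h=\sum_{\mathcal C}\sigma_{\mathcal C}\nu_{\mathcal C},\qquad E[(f,\hat h)(g,\hat h)\mid\zeta]=\sum_{\mathcal C}(f,\nu_{\mathcal C})(g,\nu_{\mathcal C}).\tag{5}$$
For $f,g\ge0$, the last sum is nonnegative and increasing in $\zeta$. All of this remains true after reweighting by a function of $\zeta$.

**Lemma 8.** *Let $\tilde P\propto w(\zeta)\mu$ be a probability measure with $w\ge0$ decreasing. Condition on $h$ on a nonempty set $K$ and on $\omega$ on the edges meeting $K$, with all edges from $K$ to its complement closed. Then $\zeta$ outside $K$ is stochastically dominated by its law under $P^K$.*

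*Proof.* Write $t=|h|$. The conditional density with respect to $P^K$ is proportional to
$$w\prod_{e=xy,\ x\in K,\ y\notin K}e^{V_e(t_y)-V_e(t_x+t_y)}.$$
It is decreasing, by convexity. So it suffices to show that $\zeta$ is positively associated under $P^K$. We recall the argument of [13].

The weight of $t$ is
$$2^{-\#\{x:\,t_x=0\}}\prod_{e=xy}e^{-[V_e(t_x+t_y)+V_e(t_x-t_y)]/2}\;Z_{\rm Ising}(\kappa),\qquad\kappa_e=\tfrac12\big[V_e(t_x+t_y)-V_e(t_x-t_y)\big].$$
The mixed second difference of each exponent is $\frac12[V_e''(t_x-t_y)-V_e''(t_x+t_y+1)]$, which is nonnegative by (A1). By convexity, $\kappa_e$ is nonnegative, increasing and supermodular in $t$. By the Griffiths inequalities, $\log Z_{\rm Ising}$ has nonnegative first and second derivatives in $\kappa$. Hence $t$ satisfies the FKG lattice condition.

Given $t$, the law of $\omega$ is the FK–Ising measure with couplings $\kappa$. It is positively associated and stochastically increasing in $t$. Association of $(t,\omega)$ follows. ∎

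For dyadic $\varepsilon$, divide $U$ into square *cells* $b$ of side $\varepsilon$. Write $v(b)$ for the mean of $v$ on $b$, and $\Pi$ for the projection onto functions constant on cells. From now on $\|\cdot\|$ is the $L^2(U)$ norm, $\bar h=\int_U\hat h$, and $N$ is large depending on $\varepsilon$.

**Lemma 9.** *Let $K$ be connected by edges, with diameter at least $\varepsilon N$. Let $g=\Pi g$ be supported on cells within distance $1/N$ of $K/N$. Then $(g,\hat h)$ has cost at most $C\varepsilon^2\|g\|^2$ under $P^K$.*

*Proof.* Let $u=0$ on $K$, and let $b$ be one of these cells. Let $b^*$ be the lattice rectangle corresponding to the $3\varepsilon$-neighbourhood of $b$ in $U$. Write $\mathcal D_b$ for the nearest-neighbour energy of $u$ in $b^*$.

The set $K\cap b^*$ meets at least $c\varepsilon N$ rows, or at least $c\varepsilon N$ columns. The one-dimensional Poincaré inequality bounds the sum of $u^2$ over these lines by $C(\varepsilon N)^2\mathcal D_b$. The lines fill a fixed fraction of $b^*$. So the Poincaré inequality in $b^*$ gives the same bound for $\sum_{b^*}u^2$.

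Thus $\hat u(b)^2\le C\mathcal D_b$. Apply Cauchy–Schwarz and the bounded overlap of the $b^*$. ∎

The next proposition is the main step. It shows that a mass term on cell averages is almost a function of $\zeta$.

**Proposition 10.** *Let $m$ be a function on $U$ bounded above and below by positive constants. Put $B(u,v)=\int m\,\Pi u\,\Pi v$, $B(u)=B(u,u)$ and $P_B\propto e^{-B(\hat h)/2}\mu$. There is a probability measure $\tilde P\propto w(\zeta)\mu$, with $w$ decreasing, such that for small $\varepsilon$*
$$\int(1+\|\Pi\hat h\|^2)\,|dP_B-d\tilde P|\le C_m\,\varepsilon^{1/4}.$$

*Proof.* Constants may depend on $m$. Define
$$S=\sum_{\mathcal C}\|\Pi\nu_{\mathcal C}\|^2,\quad W=\sum_{\mathcal C}B(\nu_{\mathcal C}),\quad\Delta=\|\Pi\hat h\|^2-S,\quad\Delta'=B(\hat h)-W.$$
Both $S$ and $W$ are increasing in $\zeta$. We take $w=e^{-W/2}1_{\{S\le t_0\}}$, with $t_0=\varepsilon^{-1/4}$.

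*Step 1.* We claim that for $t\ge1$, $k\ge0$ and any gradient functional $Y$ of bounded cost,
$$\mu(Y^{2k};S\le t)\le C_k\sqrt t.\tag{6}$$
Put $\rho=1+\bar h^2/t$. Summing over $h_0$ and using (3) gives $\mu(Y^{4k}/\rho)\le C_k\sqrt t$. By (5), $E[\bar h^2\mid\zeta]\le S$. Hence $\mu(\rho;S\le t)\le2\mu(S\le t)$, which is finite because $S\le t$ bounds $|h|$. Cauchy–Schwarz gives
$$\mu(Y^{2k};S\le t)^2\le C_k\sqrt t\,\mu(S\le t).$$
Apply this first with $k=0$ and then with general $k$.

*Step 2.* We claim that for $t\ge1$ and $k\ge1$,
$$\mu(\Delta^{2k}+\Delta'^{2k};S\le t)\le C_k\sqrt t\,(\varepsilon^2t)^k.\tag{7}$$
Given $\zeta$, both $\Delta$ and $\Delta'$ are off-diagonal quadratic forms in independent signs. Their coefficients lie between $0$ and $C(\Pi\nu_{\mathcal C},\nu_{\mathcal C'})$. By Bonami's inequality, their conditional $2k$-th moments are at most $C_kH^k$, where
$$H=\sum_{\mathcal C\ne\mathcal C'}(\Pi\nu_{\mathcal C},\nu_{\mathcal C'})^2.$$

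Call a cluster *large* if its diameter is at least $\varepsilon N$, and *small* otherwise. Then $H\le2H_1+H_2$, where $H_2$ is the contribution of pairs of small clusters and
$$H_1=\sum_{\mathcal C\text{ large}}q_{\mathcal C},\qquad q_{\mathcal C}=\sum_{\mathcal C'\ne\mathcal C}(\Pi\nu_{\mathcal C},\nu_{\mathcal C'})^2.$$

Put $s_{\mathcal C}=\|\Pi\nu_{\mathcal C}\|^2$. Hölder's inequality gives $H_1^k\le S^{k-1}\sum_{\mathcal C\text{ large}}s_{\mathcal C}(q_{\mathcal C}/s_{\mathcal C})^k$. Work under $\mu(\cdot\mid S\le t)$, and condition on a given large set $\mathcal C$ being a cluster and on its configuration. By Lemma 8, Jensen's inequality, Lemma 9 and (3), the conditional mean of $q_{\mathcal C}^k$ is at most
$$E^{\mathcal C}(\Pi\nu_{\mathcal C},\hat h)^{2k}\le C_k(\varepsilon^2s_{\mathcal C})^k.$$
Summing over $\mathcal C$ and its configuration gives $\mu(H_1^k\mid S\le t)\le C_k(\varepsilon^2t)^k$.

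For a small cluster, $\Pi\nu_{\mathcal C}$ is nonzero on at most nine cells. Hence
$$H_2\le9\varepsilon^4\sum_by_b^2,\qquad y_b=\sum_{\mathcal C\text{ small}}\nu_{\mathcal C}(b)^2.$$
Choose a cell $b'$ at distance $2\varepsilon$ from $b$. No small cluster contributes to both cells. So $y_b\le E[Y^2\mid\zeta]$ for $Y=\hat h(b)-\hat h(b')$, which has bounded cost. There are $\varepsilon^{-2}$ cells, so (6) gives $\mu(H_2^k;S\le t)\le C_k\varepsilon^{2k}\sqrt t$. This proves (7).

*Step 3.* The functional $\hat h(b)-\bar h$ has cost at most $C\log(1/\varepsilon)$, by the logarithmic singularity of the Neumann Green function. For each gradient configuration, keep one value of $h_0$ with $|\bar h|\le\frac12$. Jensen's inequality then gives
$$Z:=\mu(e^{-B(\hat h)/2})\ge\varepsilon^C.$$

*Step 4.* We integrate $(1+\|\Pi\hat h\|^2)\,|e^{-B(\hat h)/2}-w|$ against $\mu$ over four regions.

- On $\{S\le t_0,\ |\Delta|\vee|\Delta'|\le\sqrt\varepsilon\}$, we have $|e^{-B/2}-w|\le\sqrt\varepsilon\,e^{-B/2}$ and $\|\Pi\hat h\|^2\le t_0+1$. The contribution is at most $C\varepsilon^{1/4}Z$.
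- On the rest of $\{S\le t_0\}$, (7) bounds the contribution by $C_kt_0^{3/2}(\varepsilon t_0)^k$.
- On $\{S>t_0,\ \|\Pi\hat h\|^2\ge t_0/2\}$, the integrand is at most $Ce^{-ct_0-c\bar h^2}$. The contribution is at most $Ce^{-ct_0}$.
- On the remaining set, the integrand is bounded and $|\Delta|\ge S/2$. Summing (7) over dyadic ranges of $S$ bounds the contribution by $C_k\varepsilon^{2k}$.

For large $k$, the last three contributions are $O(\varepsilon Z)$, by Step 3. The same decomposition gives $|\mu(w)/Z-1|\le C\sqrt\varepsilon$. Since $\tilde E\|\Pi\hat h\|^2=\tilde ES\le t_0$, the proposition follows. ∎

## 6. Free boundary conditions

Fix a nonzero linear function $u$. We show that $\cos u$ and $\sin u$ are saturated. These functions span a dense subspace of $H^1(U)/\mathbb R$, so this proves Theorem 1 in the free setting.

Take $m$ equal to a constant $\lambda$. Unmarked variances refer to the free law.

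*Step 1: removing the mass.* For a gradient functional $Y$ and $v=\Pi v$,
$$E_B\big(Y+B(v,\hat h)\big)^2\le\operatorname{Var}Y+B(v).\tag{8}$$
To see this, take three independent variables: the free gradient $\eta$, an integer $h_0$ with weight $e^{-\alpha h_0^2}$, and a cell-constant Gaussian field $\Xi$ with density proportional to $e^{-B(\Xi)/2}$. Their joint law is Ginibre, and $Y+B(v,\Xi)$ has variance $\operatorname{Var}Y+B(v)$. Reweight by $e^{-\kappa\|\Pi\hat h-\Xi\|^2}$ and apply Lemma 3(3). Then let $\kappa\to\infty$ and $\alpha\to0$.

*Step 2: integration by parts.* Fix $\varepsilon$. From any sequence of $N$, extract a subsequence along which $(X_u,\Pi\hat h-\bar h)$ converges in law under the free measure. By Lemma 6, $\bar h\bmod1$ becomes uniform and independent of these variables.

Sum over $h_0$. The image of $\mu$ then converges to the product of this limit law with Lebesgue measure in $\bar h$. By (3), the convergence holds against any continuous function of polynomial growth multiplied by $e^{-B/2}$. Write $E_\infty$ for the resulting limit of $E_B$.

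The limit of $\mu$ is Lebesgue in the direction $1$. By Lemma 5, it is Gaussian in the direction $u$. Integration by parts in these two directions gives
$$E_\infty\big[(X_v+B(v,\hat h))\,\ell(\hat h)\big]=\ell(v),\qquad v\in\{1,u\},\tag{9}$$
whenever $\ell$ is a linear combination of $a(u,\cdot)$ and cell averages. Here $X_1=0$.

*Step 3: plane waves.* Define
$$\mathcal E(v)=B(v)-E_\infty B(v,\hat h)^2,\qquad k_{bb'}=\lambda^2\varepsilon^4E_\infty[\hat h(b)\hat h(b')].$$
Identity (9) with $v=1$ gives $\sum_{b'}k_{bb'}=\lambda\varepsilon^2$. Therefore
$$\mathcal E(v)=\tfrac12\sum_{b,b'}k_{bb'}\big(v(b)-v(b')\big)^2.\tag{10}$$

Put $Z_u=X_u+B(u,\hat h)$. By (9), $E_\infty Z_u^2=a(u)+B(u)$ and $E_\infty[Z_uB(u,\hat h)]=B(u)$. Expanding $E_\infty(Z_u-B(u,\hat h))^2\ge0$ gives $\mathcal E(u)\le a(u)$.

By (10),
$$\mathcal E(u)-\mathcal E(\cos\Pi u)-\mathcal E(\sin\Pi u)=\tfrac12\sum_{b,b'}k_{bb'}\Big(|u(b)-u(b')|^2-|e^{iu(b)}-e^{iu(b')}|^2\Big).$$
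The brackets are nonnegative and bounded. So the right side is the expectation of a quadratic form in the $\hat h(b)$ with nonnegative coefficients, bounded in absolute value by $C_u\lambda^2\|\Pi\hat h\|^2$. Its expectation under $\tilde P$ is nonnegative, by (5). Proposition 10 now gives
$$\mathcal E(\cos\Pi u)+\mathcal E(\sin\Pi u)\le a(u)+C_{\lambda,u}\,\varepsilon^{1/4}.\tag{11}$$

*Step 4: conclusion.* Let $f$ be a dyadic step function of mean zero, with $\varepsilon$ so small that $\Pi f=f$. For $v=\Pi v$, apply (8) to $Y=(f,\hat h)$ and $v-f/\lambda$. Along our subsequence this gives
$$\liminf\operatorname{Var}(f,\hat h)\ge2(f,v)-\|f\|^2/\lambda-\mathcal E(v).$$
Use this with $(f_1,\cos\Pi u)$ and $(f_2,\sin\Pi u)$, and apply (11). The original sequence was arbitrary. Letting $\varepsilon\to0$ and then $\lambda\to\infty$, we obtain
$$\liminf_N\big[\operatorname{Var}(f_1,\hat h)+\operatorname{Var}(f_2,\hat h)\big]\ge2(f_1,\cos u)+2(f_2,\sin u)-a(u).$$

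Mean-zero dyadic step functions are dense in $\mathcal H^*$. By (3), we may therefore replace $f_1$ and $f_2$ by $a(\cos u,\cdot)$ and $a(\sin u,\cdot)$. Since $a(u)=a(\cos u)+a(\sin u)$, we get
$$\liminf_N\big[\operatorname{Var}X_{\cos u}+\operatorname{Var}X_{\sin u}\big]\ge a(\cos u)+a(\sin u).$$
Together with the upper bounds, this shows that both functions are saturated. ∎

## 7. Dirichlet and periodic boundary conditions

### 7.1 A square

Let $Q_s$ be the open square of half-side $s$ concentric with $U$, and let $D=Q_{1/4}$. Let $f\ge0$ be a dyadic step function compactly supported in $D$. Such functions span a dense subspace of $H^{-1}(D)$. So it suffices to prove
$$\liminf_N\operatorname{Var}_{D_N}(f,\hat h)\ge\sup_{v\in H^1_0(D)}\{2(f,v)-a(v)\}.\tag{12}$$

Choose dyadic $s_0<s_1<s_2<s_3<\frac14$ with $\operatorname{supp}f\subset Q_{s_0}$, and choose $\delta>0$. Put
$$A=Q_{s_1}\setminus Q_{s_0},\qquad R=Q_{s_3}\setminus Q_{s_2},\qquad g=1_{U\setminus Q_{3/8}},\qquad m=\delta+\lambda1_A.$$
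Let $\tilde P$ be given by Proposition 10. In this subsection, "in the limit" means $N\to\infty$, then $\varepsilon\to0$, then $\lambda\to\infty$. Constants may depend on $f$, $\delta$ and the $s_i$.

*Step 1: the limiting field.* By Section 6 and Lemma 6, as $N\to\infty$ the cell averages under $P_B$ converge, with moments, to those of the Gaussian field with energy $a+B$ on $H^1(U)$. As $\varepsilon\to0$, this form converges in norm to $a(v)+\int mv^2$. That form is increasing in $\lambda$.

Now apply Proposition 10. Under $\tilde P$, pairings with finitely many dyadic step functions converge in the limit, in law and with second moments. The limit is the centred Gaussian field $\Phi$ with energy $a(v)+\delta\|v\|^2$ on $\{v\in H^1(U):v=0\text{ on }A\}$. Its parts inside and outside $A$ are independent.

Let $\gamma(x)$ be the covariance of $\Phi(x)$ with $(g,\Phi)$. It solves $(-\nabla\cdot\Sigma^{-1}\nabla+\delta)\gamma=g$ outside $\overline{Q_{s_1}}$. It is nonnegative by its variational characterisation. The strong maximum principle gives $\gamma\ge c>0$ on $R$.

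For small dyadic $r$, put $T=\log^2(1/r)$ and define
$$\mathcal T=\{(g,\hat h)\ge T\},\qquad\mathcal G=\{\hat h(b)\ge2\text{ for every cell }b\subset R\text{ of side }r\}.$$
For these cells, $\operatorname{Var}\Phi(b)\le C\log(1/r)$. Gaussian regression on $(g,\Phi)$ shows that, in the limit,
$$\tilde P(\mathcal T)\ge e^{-CT^2},\qquad\tilde P(\mathcal G^c\mid\mathcal T)\le r^{-2}e^{-cT^2/\log(1/r)}.\tag{13}$$

*Step 2: boundary clusters contribute little to $(f,\hat h)$.* Let $K$ be the union of the clusters meeting $\Lambda_N\setminus D_N$. Let $\hat h_K$ be the interpolation of $h1_K$. Call a cluster $\mathcal C\subset K$ *crossing* if $(f,\nu_{\mathcal C})>0$.

A crossing cluster meets at least $c/r$ cells of side $r$ in $R$. Let $f_{\mathcal C}$ be the uniform probability density on the union of the cells of $R$ that it meets. Then $f_{\mathcal C}\le r^{-2}1_R$ and $\|f_{\mathcal C}\|^2\le C/r$. By Lemma 9 at scale $r$, the functional $(f_{\mathcal C},\hat h)$ has cost at most $Cr$ under $P^{\mathcal C}$.

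Put $p_{\mathcal C}=\sum_{\mathcal C'\ne\mathcal C}(f_{\mathcal C},\nu_{\mathcal C'})^2$. By (5), termwise Jensen and (3), we have $E^{\mathcal C}\cosh(c\sqrt{p_{\mathcal C}/r})\le C$. Lemma 8 therefore gives
$$\tilde P\big(p_{\mathcal C}>\sqrt r\ \big|\ \mathcal C\text{ is a cluster, and its configuration}\big)\le Ce^{-cr^{-1/4}}.\tag{14}$$

Call a crossing cluster *heavy* if $(f_{\mathcal C},\nu_{\mathcal C})>1$. Call it *exceptional* if it is not heavy and $p_{\mathcal C}>\sqrt r$. We treat the three kinds of crossing cluster in turn.

- **Heavy clusters.** By (5), their contribution to $(f,\hat h_K)$ has absolute first moment at most
$$r^{-2}\tilde E\sum_{\mathcal C}(f,\nu_{\mathcal C})(1_R,\nu_{\mathcal C})=r^{-2}\tilde E[(f,\hat h)(1_R,\hat h)].$$
This vanishes in the limit, by the independence in Step 1.
- **Exceptional clusters.** By (5) and (14), their contribution has second moment at most $Ce^{-cr^{-1/4}}\tilde E(f,\hat h)^2$.
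- **Other crossing clusters.** Suppose that $\zeta$ has such a cluster $\mathcal C$. On $\mathcal G$ we have $(f_{\mathcal C},\hat h)\ge2$, so $\sum_{\mathcal C'\ne\mathcal C}\sigma_{\mathcal C'}(f_{\mathcal C},\nu_{\mathcal C'})\ge1$. Hoeffding's inequality gives $\tilde P(\mathcal G\mid\zeta)\le e^{-1/(2\sqrt r)}$.

Consequently, for each $\alpha>0$, in the limit
$$\tilde P\big(|(f,\hat h_K)|>\alpha,\ \mathcal G\big)\le C_\alpha e^{-cr^{-1/4}}.$$
Since $T^2=\log^4(1/r)\ll r^{-1/4}$, (13) gives
$$\tilde P\big(|(f,\hat h_K)|>\alpha\ \big|\ \mathcal T\big)\longrightarrow0\tag{15}$$
when the limit is followed by $r\to0$.

*Step 3: conclusion.* The event $\mathcal T$ is determined by the heights on $K$. Condition on $K$ and its configuration. Lemma 8 and (5) bound the conditional mean of $(f,\hat h-\hat h_K)^2$ by $E^K(f,\hat h)^2$. Since $K\supset\Lambda_N\setminus D_N$, Lemma 3(3) gives
$$\tilde E\big[(f,\hat h-\hat h_K)^2\mid\mathcal T\big]\le\operatorname{Var}_{D_N}(f,\hat h).$$

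By the independence in Step 1, the law of $(f,\hat h)$ given $\mathcal T$ tends to that of $(f,\Phi)$. By (15), the same holds for $(f,\hat h-\hat h_K)$. Fatou's lemma gives
$$\liminf_N\operatorname{Var}_{D_N}(f,\hat h)\ge\operatorname{Var}(f,\Phi)=\sup_{v\in H^1_0(Q_{s_0})}\{2(f,v)-a(v)-\delta\|v\|^2\}.$$
Letting $\delta\to0$ and $s_0\to\frac14$ proves (12).

### 7.2 General domains and the torus

Let $v$ be smooth and supported in a small open square $Q$ compactly contained in the domain, or in the torus. Choose $N'$ proportional to $N$, up to rounding, and an integer translate of $(Q_{1/4})_{N'}$ approximating $NQ$. Restricting to heights that vanish off this translate is conditioning on a subgroup. It therefore decreases $\operatorname{Var}X_v$.

In the rescaled coordinates, $v$ converges in $H^1_0(Q_{1/4})$ to a fixed function. That function has energy $a(v)$, because $a$ is invariant under translations and dilations. Section 7.1 and stationarity show that $v$ is saturated.

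By partitions of unity, such functions span a dense subspace of $\mathcal H$. This completes the proof of Theorem 1. ∎

## 8. Proof of Corollary 2

**(i)** Fix a large integer $k$. By Lemma 3(3), for large $N$ the Laplace transform lies between those for Dirichlet and free conditions on $[-k,k]^2$. Theorem 1 applies to both, after translation and scaling. Since $f$ has mean zero, its Dirichlet and Neumann Green energies both tend to its full-plane energy as $k\to\infty$.

**(ii)** We have $h_0=\sum F_e\eta_e$, where $-F_e$ is the flux of $x/(2\pi|x|_2^2)$ through the edge dual to $e$. These coefficients are $O((1+|x|)^{-1})$. On neighbouring parallel edges they differ by $O((1+|x|)^{-2})$. Decoupling into translates of $\Lambda_L$ gives
$$v_N\le C\big(\|\Sigma_L\|+1/L\big)\log N+C_L.$$
Hence $\Sigma=0$ implies $v_N=o(\log N)$.

For any bounded probability density $f$ on $D=(-1,1)^2$, domain monotonicity gives $\operatorname{Var}_{D_N}(f,\hat h)\le v_{2N}$. If $\Sigma\ne0$, the limit of the left side is unbounded over such $f$. Since $v_N$ is increasing, $v_N\to\infty$.

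For the nearest-neighbour model with a single unbounded potential satisfying (A1), Lammers [5] proved that either $v_N$ is bounded, or $v_N\ge c\log N$ for all large $N$. This gives the equivalence.

**(iii)** The function $e^{-t|n|^p}$ is the characteristic function of a symmetric stable law, so it is a mixture of cosines. By Lemma 3(3), $\Sigma$ increases with $\beta$ and decreases with the $c_e$.

By Lemma 4, $\operatorname{tr}\Sigma=\inf_L(\mathbf E\operatorname{tr}\Sigma_L+C/L)$, with $C$ locally uniform in $\beta$. So $\operatorname{tr}\Sigma$ is upper semicontinuous in $\beta$. By Theorem 1(a), the set $\{\Sigma\ne0\}$ equals $\{\operatorname{tr}\Sigma\ge4/\pi\}$, and is therefore closed. Comparison with independent edges gives $\Sigma\to0$ as $\beta\to0$, so $\beta_c>0$.

The homogeneous nearest-neighbour model has $v_N\ge c\log N$ at large $\beta$, by [4] for $p=1,2$ and by [6] for all $p\in[1,2]$. Part (ii) and monotonicity give $\beta_c<\infty$ in the nearest-neighbour case.

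For $p=2$ and general $J$, the energy in $\Lambda_L$ is at most a constant times the nearest-neighbour energy. The difference is a nonnegative quadratic form $Q$, and $e^{-Q}$ is a mixture of cosines. Lemma 3(3) reduces this case to the previous one. ∎
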